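\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\bT}{\bar\Theta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{How regular is a Brakke flow with multiplicity?}
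\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\mu_t)$ be an $m$-dimensional integral Brakke flow, of any codimension and any multiplicity. We show that for almost every $t$, away from a closed set of $\cH^m$-measure zero, $\mu_t$ is locally an integer multiple of a smooth embedded submanifold. Brakke proved this for flows of unit density, and the static case was settled only recently. The proof is a frequency argument, showing that sheets of the flow which approach one another faster than any power must coincide.
\end{abstract}

\maketitle

\section{Introduction}

Brakke flows are the weak solutions obtained by taking limits of mean curvature flows (MCF), and such limits may carry multiplicity. The basic regularity theorem for them assumes that they do not. Brakke \cite{Bra} proved that an integral flow whose density is one almost everywhere is smooth near $\cH^m$-almost every point at almost every time; see \cite{KT,To} for modern proofs. The unit density hypothesis is not preserved by limits, so one is led to ask \textit{what remains of this theorem without it}.

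Multiplicity has been excluded for important classes of flows, notably by Bamler and Kleiner \cite{BK} in $\R^3$, and the one-dimensional flows of Kim and Tonegawa \cite{KiT} are $W^{2,2}$ networks at almost every time. For a general integral flow, almost every time slice is $C^2$ rectifiable by Menne \cite{Me3}, and Liu and Workman \cite{LW} showed that the tangent flow is a static plane at almost every point. The question was open even for static flows, that is, for stationary integral varifolds \cite{BDD}. Brena, De Lellis and Franceschini \cite{BDF} proved that these are $C^\infty$ rectifiable, and their almost everywhere regularity was established in September 2026 in \cite{AE} (see \cite{CO} for the sharp dimension bound).

Rectifiability does not describe the flow in any open set, and the results of \cite{AE,CO} require $H=0$. Our main theorem treats all integral Brakke flows.

\begin{theorem}\label{main}
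Let $(\mu_t)$ be an $m$-dimensional integral Brakke flow in an open set $U\subset\R^{m+n}$, where $m,n\geq1$. For almost every $t$ there is a relatively closed set $\Sigma_t\subset U$ with $\cH^m(\Sigma_t)=0$, such that in $U\setminus\Sigma_t$ the measure $\mu_t$ is locally an integer multiple of the volume measure of a $C^\infty$ embedded submanifold.
\end{theorem}

For static flows this is the Euclidean theorem of \cite{AE}, from which we import one estimate, stated as (C) in Section \ref{sec_excess}. We deduce Theorem \ref{main} from the following unique continuation result.

\begin{theorem}\label{ucp}
Suppose that the parabolic blow-ups of an integral Brakke flow at $(\bx_0,t_0)$ converge, locally uniformly in $t\in\R$, to a static plane $\Pi$ of multiplicity $Q$. Suppose that for small $r$ there are smooth MCFs, graphical over $\Pi$ at scale $r$ with slopes tending to zero, such that in $B_r(\bx_0)\times(t_0-r^2,t_0+r^2)$ the support of the flow lies within distance $O(r^N)$ of them, for every $N$. Then near $\bx_0$, the measure $\mu_{t_0}$ is $Q$ times the volume measure of a smooth submanifold.
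\end{theorem}

The guiding idea comes from Daniels-Holgate and Hershkovits \cite{DH}, who showed that two flows with a compact singularity cannot be super-polynomially close unless they agree. They measure one flow against the other, rather than against the tangent flow. They then control the frequency of the difference, because all errors in its evolution are integrable in logarithmic time.

Here the two flows are replaced by the $Q$ sheets of a single flow. We measure them against a smooth family $N_t$ which follows their average and solves MCF up to an error. Let $z$ be the normal displacement from $N_t$, let $\vt$ be the squared tilt, and put $T=t_0-t$. With Gaussian weights, the natural frequency is
\[
U=\frac{T\int\vt\,d\mu_t}{\int|z|^2\,d\mu_t}.
\]
However, Brakke's inequality controls mass and says nothing about the evolution of tilt. We must therefore put twice the mass excess in the numerator. The price is an error given by the \emph{signed excess}
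\[
\sigma=2\,(\text{mass excess})-(\text{tilt excess}).
\]
Small necks between the sheets can make $\sigma$ as large as the tilt excess in absolute value, but only its positive part matters. We bound this part by $|\log h|^{-10}$ times the tilt excess, where $h$ is the height. When $h$ decays like a power of $T$, this coefficient is integrable in $\log(1/T)$, which is what the scheme of \cite{DH} needs.

For stationary varifolds such a bound is the key estimate of \cite{AE}. The approximation by smooth solutions follows \cite{BDF}, and $N_t$ is a parabolic center manifold in the sense of \cite{Alm,DS,AE}. We use the frequency inequality in an integrated (Carleman) form, as in the linear theory of \cite{Po,EF}. The new ingredients are the signed excess estimate for mean curvature in $L^2$, and the derivation of the frequency inequality from Brakke's inequality alone.

\begin{remark}
One might try to transfer the estimate of \cite{AE} to time slices by compactness. This gives no rate, and without a rate the errors are not integrable. We use compactness only to start an induction on the size of the excess.
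\end{remark}

\begin{remark}
Theorem \ref{main} concerns time slices, and we do not claim smoothness in a space-time neighborhood when $Q\geq2$. Already for the heat equation, a local solution can vanish identically at one time without vanishing at nearby times.
\end{remark}

Section \ref{sec_excess} proves the signed excess estimate. Section \ref{sec_freq} constructs $N_t$ and proves a normalized form of Theorem \ref{ucp}. Both theorems are deduced in Section \ref{sec_proof}. The Appendix contains the computations in the normal gauge. Taking a product with a line, we may assume $m\geq2$. Constants in $\lesssim$ and $O(\cdot)$ depend only on $m,n,Q$, unless stated otherwise.

\section{Signed excess with mean curvature errors}\label{sec_excess}

Write points as $(x,z)\in\R^m\times\R^n$ and let $\pi(x,z)=x$. Let $B_r(y)\subset\R^m$ be the closed ball and $\bC_r(y)=\pi^{-1}B_r(y)$. We identify planes with their orthogonal projections. If $S$ is the tangent plane of a varifold and $\Pi$ is the horizontal plane, put $\vt=\frac12|S-\Pi|^2=m-\tr(S\Pi)$.

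Call $\mu$ \emph{admissible} if it is an integral varifold in $\bC_{10}$ with bounded support, generalized mean curvature $H\in L^2(\mu)$, and $\mu(\bC_{10})\leq(Q+\frac12)\omega_m10^m$. With $q$ the integer nearest to $\mu(\bC_1)/\omega_m$, set
\[
M=\pi_\#\mu-q\,dx,\qquad D=\pi_\#(\vt\mu),\qquad\sigma=2M-D.
\]
A \emph{test function} is a $1$-Lipschitz function $0\leq\zeta\leq1$ supported in $B_1$. The goal of this section is the following estimate.

\begin{theorem}\label{signed}
There are $k_0<\infty$ and $\alpha>0$ such that for every real $k\geq k_0$:
\begin{itemize}
\item[$(P_k)$] If $\mu$ is admissible, $\int\vt\,d\mu\leq e^{-k}$ and $\int|H|^2d\mu\leq\alpha e^{-10k}$, then $\sigma(\zeta)\leq k^{-10}e^{-k}$ for every test function $\zeta$.
\end{itemize}
\end{theorem}

We use three known facts. In (A) and (B), $\mu$ is admissible and $\cD$ is any measure of sufficiently small total mass with $\cD\geq\pi_\#((\vt+|H|^2)\mu)$.

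\textbf{(A) Lipschitz approximation} (\cite[Ch.~3]{Alm}, \cite[5.4]{Bra}, in the form of \cite{Me1}, applied at each scale). We have $q\leq Q$, and there are $\eps_0>0$ and a $C$-Lipschitz $q$-valued function $u$ on $B_6$ with the following properties. If $y\in B_6$ and $\cD(B_t(y))\leq\eps_0t^m$ for all $t\in[r,1]$, then $|\mu(\bC_t(y))/\omega_mt^m-q|\leq\frac14$ for these $t$. Over the set $\cK$ of those $y$ for which the hypothesis holds for every $r>0$, $\mu$ is the graph of $u$.

Vitali's lemma then gives $|M|(B_4)\lesssim\cD(B_{10})$. It also shows that if $y\in B_5$, $r\le\frac12$, and the hypothesis holds at $y$ with $2^{-m}\eps_0$ in place of $\eps_0$, then
\begin{equation}\label{badmass}
\mu(\bC_r(y)\setminus\pi^{-1}\cK)\lesssim\cD(B_{2r}(y)).
\end{equation}

\textbf{(B) Lower density.} Call a point \emph{dense} if every ambient ball of radius $t\leq1$ centered at it has mass at least $c(m)t^m$. The non-dense points over $B_8$ have $\mu$-measure $\lesssim\int|H|^2d\mu$. This follows from the isoperimetric inequality \cite[8.3]{All} and Besicovitch's theorem.

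\textbf{(C) The stationary estimate} (\cite[Theorem 3.1]{AE}, restated in \cite[\S3.2]{CO}). Let $q\geq1$ and let $T$ be large in terms of $m,n,q$. If $\mu$ is a stationary integral varifold in $\bC_5$, supported in $\{|z|\leq1\}$, with $(|M|+D)(B_4)\leq e^{-T}$, then $\sigma(\zeta)\leq T^{-11}e^{-T}$ for every test function. (The factor in \cite{AE} is smaller than every power of $1/T$.)

If $q=0$, there are no dense points over $B_1$, and $(P_k)$ follows from (B). So assume $q\geq1$.

\begin{lemma}\label{base}
There is $k_0$ such that for every $k_1\geq k_0$, some $\alpha>0$ makes $(P_k)$ true for all $k\in[k_0,k_1]$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples $\mu_i$ with $\alpha_i\to0$, levels converging to some $k\in[k_0,k_1]$, and uniformly convergent test functions. By (B), all but $o(1)$ of the mass over $B_7$ lies in a bounded number of slabs $B_7\times B^n_2(z)$. After passing to a subsequence, group the slabs which stay at bounded distance from one another, and translate each group vertically. Allard's compactness theorem gives finitely many stationary integral limits, with no loss of mass.

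By the height bound for stationary varifolds of small tilt (see \cite{BDD,BDF}), over $B_5$ these limits split into stationary pieces of small height. Translate the pieces into $\{|z|\leq1\}$ and add them. The measures $M$ and $D$ of the sum are the weak limits of those of $\mu_i$, so $(|M|+D)(B_4)\lesssim e^{-k}$. Now (C) gives $\sigma(\zeta)\lesssim k^{-11}e^{-k}$, a contradiction if $k_0$ is large.
\end{proof}

We turn to the inductive step. Increase $k_0$ so that $e^{-k_0}$ is much smaller than $\eps_0$. Assume that $\alpha\leq1$, that $k$ is large, and that $(P_j)$ holds for $k_0\leq j\leq k/2$. Let $\mu,\zeta$ be as in $(P_k)$, and suppose that $\sigma(\zeta)>0$. We will choose parameters in the order
\[
\Lambda,\quad(\eps,\eta),\quad n_0,\quad\delta,\quad j_0,\quad k,
\]
and $o(1)$ refers to $k\to\infty$, uniformly in $\alpha$. Put
\[
\lambda=e^{-k},\qquad\cW=\alpha^{-1}\lambda^{-8}\pi_\#(|H|^2\mu),\qquad\cD=D+\cW,
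\]
so that $\cW(B_{10})\leq\lambda^2$ and $\cD(B_{10})\leq2\lambda$. For $y\in B_3$ and $j\leq k/2$, define the stopping radius
\[
r_j(y)=\sup\{r\leq1:\cD(B_r(y))\geq e^{-j}r^m\},
\]
with $\sup\emptyset=0$. It is $o(1)$, and it is nondecreasing in $j$.

Suppose $j\geq k_0+3m$ and $r_j(y)\leq t\leq\frac1{10}$. By (A), the rescaling of $\mu$ from $\bC_{10t}(y)$ to $\bC_{10}$ satisfies the hypotheses of $(P_{j-3m})$, with the same $q$. Hence
\begin{equation}\label{induct}
\sigma(\xi)\lesssim j^{-10}e^{-j}t^m\,\sup(\xi+t|\nabla\xi|)\qquad\text{for $\xi\geq0$ supported in $B_t(y)$.}
\end{equation}

\begin{lemma}\label{sum}
Let $k_0+3m\leq j\leq k/2$ and $R(x)=\sup_y(r_j(y)-|x-y|)_+$. Then $e^{-j}|\{R>0\}|\lesssim\lambda$, and every Lipschitz function $\xi\geq0$ supported in $B_1$ satisfies
\[
\sigma(\xi)\lesssim j^{-10}e^{-j}\int_{\{R>0\}}\ \sup_{B_{R(x)/2}(x)}\big(\xi+R(x)|\nabla\xi|\big)\,dx+e^{-j}\lambda\sup\xi.
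\]
\end{lemma}

\begin{proof}
The first claim is Vitali's lemma. As $R$ is $1$-Lipschitz, $\{R>0\}$ carries a partition of unity with gradients $\lesssim1/R$, subordinate to balls $B_{R(x_i)/10}(x_i)$ of bounded overlap. Apply \eqref{induct} to each piece, with $t=R(x_i)\geq r_j(x_i)$.

The set $\{R=0\}$ lies in $\cK$, and almost everywhere over it $\vt\lesssim e^{-j}$. The Jacobian of $\pi$ on $S$ is $1-\vt/2+O(\vt^2)$. So there $\sigma\lesssim\pi_\#(\vt^2\mu)\lesssim e^{-j}D$.
\end{proof}

Next we record the identities behind the elliptic frequency. Fix a center $y\in B_2$, write $x$ for $x-y$, and let a dot denote $r\,d/dr$. Put $\varphi=(1-|x|^2/r^2)_+^4$ and $\chi=8(1-|x|^2/r^2)_+^3$, and define
\begin{gather*}
\Theta(r)=r^{2-m}\cD(B_r(y)),\qquad\cG(r)=\int_0^r\min(\Theta(t),t^2)\frac{dt}t,\\
D_\varphi=r^{2-m}D(\varphi),\qquad\sigma_\varphi=r^{2-m}\sigma(\varphi),\qquad E=D_\varphi+\sigma_\varphi=2r^{2-m}M(\varphi).
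\end{gather*}
For a function $F=F(z)$ with $0\leq F\leq w^2$ and $|\nabla^2F|\lesssim1$, define
\[
I_F=r^{-m}\!\int\chi F\,d\mu,\qquad J_F=\tfrac12r^{-m}\!\int\chi\,\nabla F\cdot Sx\,d\mu,\qquad\Gamma=r^{-m}\!\int\chi|S^\perp x|^2d\mu.
\]
Test the first variation with $\varphi x$, $\chi Fx$ and $\frac12\varphi\nabla F$, and use that $H\perp S$ \cite[5.8]{Bra}. For $r_{k_0}(y)\leq r\leq\frac1{10}$ and $w\lesssim r$ this gives
\begin{align}
\dot E&=2\Gamma+2\sigma_\varphi+O(r\lambda^4\Theta),\label{idE}\\
\dot I_F&=2J_F+O(w^2r^{-2}\Theta),\label{idI}\\
J_F&=\tfrac12r^{2-m}\int\varphi\,\tr_S\nabla^2F\,d\mu+O(\lambda^4r^2).\label{idJ}
\end{align}
Since $|\tr_S\nabla^2F|\lesssim\vt$, we have in particular
\begin{equation}\label{crudeI}
|\dot I_F|\lesssim\Theta+\lambda^4r^2.
\end{equation}
Also $\nabla F\cdot Sx=-\nabla F\cdot S^\perp x$. So $J_F^2\leq I_F\Gamma$ whenever $|\nabla F|^2\leq4F$.

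\begin{lemma}\label{green}
Regard $u(y)$ as a finite subset of $\R^n$. For $r_{k_0}(y)\leq r\leq\frac1{40}$,
\[
r^{-m}\int_{\bC_r(y)}\min(\dist(z,u(y)),r)^2d\mu\lesssim\cG(4r)+\lambda r^2.
\]
\end{lemma}

\begin{proof}
The function $G(z)=(\sum_{c\in u(y)}|z-c|^{-2})^{-1}$ is comparable to $\dist(z,u(y))^2$, and $|\nabla^2G|\lesssim1$. Let $F_t=t^2\theta(G/t^2)$, where $\theta$ is smooth and nondecreasing, equal to the identity on $[0,C]$, and constant beyond $2C$. If $C$ is large, $\partial_tF_t$ vanishes on the graph of $u$ over $B_t(y)$. By \eqref{badmass} and \eqref{crudeI},
\[
t\,\tfrac d{dt}I_{F_t}(t)\lesssim\Theta(2t)+\lambda^4t^2.
\]
Integrate from $r_{k_0}(y)$ to $2r$. The initial value is $\lesssim r_{k_0}(y)^2\lesssim\cG(2r_{k_0}(y))$.
\end{proof}

The assumption $\sigma(\zeta)>0$ leaves little room for negative signed excess. For integers $j\in[j_0,k/2]$, let $E_j$ be the set of $y$ with $\zeta(y)\geq\delta$ such that
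\[
\sigma_\varphi(r)<-j^{-2}\Theta(r)\qquad\text{for some }r\in[r_j(y),\delta/2].
\]
Take finitely many disjoint such balls $B_{r_i}(y_i)$, with kernels $\varphi_i$. Then $\xi=\zeta-\frac\delta2\sum\varphi_i$ is nonnegative. The function $R$ of level $j-2m$ is at most $r_i$ on $B_{r_i}(y_i)$. Indeed, a stopping ball of that level with radius $r>r_i$ meeting $B_{r_i}(y_i)$ would force $r_j(y_i)\geq3r$. So Lemma \ref{sum} gives $\sigma(\xi)\lesssim j^{-10}\lambda$, and
\[
0<\sigma(\zeta)\leq Cj^{-10}\lambda-\tfrac\delta2j^{-2}\sum_i\cD(B_{r_i}(y_i)).
\]
By Besicovitch's theorem, $\cD(E_j)\lesssim\delta^{-1}j^{-8}\lambda$.

Call a point $y$ with $\zeta(y)\geq\delta$ \emph{good} if it lies in no $E_j$ and $\cW(B_r(y))\leq\frac12\cD(B_r(y))$ for all $r\leq1$. Let $\cX$ be the sum of two measures: the restriction of $\cD$ to the points of $\{\zeta\geq\delta\}$ which are not good, and $m$ times the projection of the non-dense part of $\mu$ over $B_8$. Call a good point \emph{very good} if $\zeta(y)\geq2\delta$ and $\cX(B_r(y))\leq\eps\,\cD(B_r(y))$ for all $r\leq1$. By (B) and Besicovitch's theorem,
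\begin{equation}\label{exc}
\cD(\{\zeta\geq2\delta\}\setminus\{\text{very good points}\})\lesssim\big(\eps^{-1}\delta^{-1}j_0^{-7}+o(1)\big)\lambda.
\end{equation}
In the next three lemmas, $2^{-n_0-3}k\leq\kappa\leq k/3$.

\begin{lemma}\label{bound}
Let $y$ be good, $r_\kappa(y)\leq r\leq\delta/100$, and $\bT=e^{-\kappa}r^2$. For $e^{j_0}\bT^{1/2}\leq t\leq10r$,
\[
\Theta(t)\lesssim\bT,\qquad|\sigma_\varphi(t)|\lesssim\frac{\bT}{\log^2(t^2/\bT)},\qquad\cG(t)\lesssim\bT\big(e^{2j_0}+\log(t^2/\bT)\big).
\]
\end{lemma}

\begin{proof}
We prove $\Theta\leq C_1\bT$ by downward induction on dyadic scales. It holds on $[r,10r]$ if $C_1\geq100$. Suppose it holds on $[t,10r]$, where $t\leq r$. Every $t'$ in this interval satisfies $t'\geq r_j(y)$ for $j=\lfloor\log(t'^2/C_1\bT)\rfloor-1$, and $j\geq\frac12\log(t'^2/\bT)\geq j_0$. Then \eqref{induct} bounds $\sigma_\varphi(t')$ from above, and $y\notin E_j$ bounds it from below. This gives $|\sigma_\varphi(t')|\lesssim C_1\bT j^{-2}$.

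Integrating \eqref{idE} from $2t$ to $2r$, we get $D_\varphi(2t)\lesssim(1+C_1/j_0)\bT$. Since $\cD\leq2D$ on balls centered at $y$, we have $\Theta\lesssim D_\varphi(2t)$ on $[t/2,t]$. This closes the induction when $C_1$ is a large constant and $j_0\gg C_1$. The bound on $\cG$ follows by integration.
\end{proof}

Now let $y$ be very good with $r=r_\kappa(y)>0$. Set $\bT=\Theta(r)=e^{-\kappa}r^2$ and $w_\kappa=(\kappa\bT)^{1/2}$.

\begin{lemma}\label{heights}
There is $C_2=C_2(m,n,Q)$ such that every dense point $(y',z')$, with $y'\in B_{8r}(y)$ good, satisfies $\dist(z',u(y))\leq C_2w_\kappa$.
\end{lemma}

\begin{proof}
Suppose not, and put $w=C_2w_\kappa/2$. Let $F$ be a bump function supported in $B^n_w(z')$ and equal to $w^2$ on $B^n_{w/2}(z')$. We work with center $y'$. Density gives $I_F(w)\gtrsim w^2$. Lemma \ref{bound} applies at $y'$ with radius $8r$ and level $\kappa-m$. Together with \eqref{crudeI}, it gives $I_F(8r)\geq cw^2-C\kappa\bT$. On the other hand, $F\leq\min(\dist(z,u(y)),r)^2$. So Lemmas \ref{green} and \ref{bound} at $y$ give $I_F(8r)\lesssim\kappa\bT$. This is impossible for large $C_2$.
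\end{proof}

The next lemma is a reverse H\"older inequality. Its constant degenerates like $1/\kappa$, as it would along a catenoidal neck, but gains an arbitrarily large factor $\Lambda$.

\begin{lemma}\label{RH}
Given $\Lambda$, there are $\eps,\eta>0$ such that the following holds for large $k$. If no two points of $u(y)$ are at a distance in $[\eta w_\kappa,w_\kappa/\eta]$, then, with $\beta=m/(m+1)$,
\[
\Big(r^{-m}\int_{\bC_{2r}(y)}\vt^\beta d\mu\Big)^{1/\beta}\gtrsim\frac\Lambda\kappa e^{-\kappa}.
\]
The implied constant does not depend on $\Lambda$.
\end{lemma}

\begin{proof}
\emph{Step 1: a starting radius.} Let $\gamma>0$ be small in terms of $\Lambda$, and put $r'=e^{\gamma\kappa/2}\bT^{1/2}$. By Lemma \ref{bound}, $\cG(r')\lesssim\gamma\kappa\bT$. If $\Lambda\cG>\kappa\Theta$ on an interval $(t,r]\subset[r',r]$, then the logarithmic derivative of $\cG$ is at most $\Lambda/\kappa$ there. Hence $\cG(t)\geq e^{-\Lambda}\kappa\bT/\Lambda$. For small $\gamma$ this fails at $t=r'$. So there is a largest $r_1\in[r',r]$ with $\Lambda\cG(r_1)\leq\kappa\Theta(r_1)$, and it satisfies
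\[
\Theta(r_1)\geq e^{-\Lambda}\bT.
\]
On $[2r_1,8r]$ we have $|\sigma_\varphi|\lesssim(\gamma\kappa)^{-2}\bT$. As this interval has logarithmic length at most $\kappa$, \eqref{idE} gives $\Theta(r_1)\lesssim E\lesssim\bT$ on it.

\emph{Step 2: the height.} For small $\eta$, the points of $u(y)$ form clusters of diameter less than $\eta w_\kappa$, at mutual distances greater than $w_\kappa/\eta$. Choose one point in each cluster, and let $d(z)$ be the distance to the chosen points. Let $F=\theta(d)^2$, where $0\leq\theta'\leq1$, $|\theta''|\lesssim1/w_\kappa$, $\theta(t)=t$ for $t\leq2C_2w_\kappa$, and $\theta$ is constant beyond $4C_2w_\kappa$. Then $|\nabla F|^2\leq4F$. Note that $w_\kappa=o(r')$.

By Lemma \ref{heights}, $\frac12\tr_S\nabla^2F=\vt$ over $B_{8r}(y)$, except on the part of $\mu$ counted by $\cX$. So \eqref{idJ} gives $|J_F-E|\lesssim(\eps+o(1))\bT$ on $[2r_1,8r]$. We choose $\eps$ so that $|J_F/E-1|\leq1/\Lambda$ there. By Lemma \ref{green}, if $\eta^2\leq e^{-\Lambda}/\Lambda$ then
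\[
I_F(2r_1)\lesssim\cG(8r_1)+\bT+\eta^2\kappa\bT\lesssim\frac\kappa\Lambda\Theta(r_1)\lesssim\frac\kappa\Lambda E(2r_1).
\]

\emph{Step 3: the frequency.} By \eqref{crudeI}, $I_F\lesssim\kappa\bT$ on $[2r_1,8r]$. By \eqref{idE}, \eqref{idI} and $J_F^2\leq I_F\Gamma$, the inverse frequency satisfies
\[
r\frac d{dr}\Big(\frac{I_F}E\Big)\leq2\frac{J_F}E\Big(1-\frac{J_F}E\Big)+o(1)\leq\frac3\Lambda.
\]
Therefore $I_F(8r)\lesssim\kappa\bT/\Lambda$.

Apply the Michael--Simon inequality to $F$ times a cutoff, using $|\nabla^SF|\lesssim F^{1/2}\vt^{1/2}$. It gives
\[
\Big(r^{-m}\int_{\bC_{2r}(y)}F^{\frac m{m-1}}d\mu\Big)^{\frac{m-1}m}\lesssim I_F(8r)+\bT\lesssim\frac\kappa\Lambda\bT.
\]
Finally, $\bT\lesssim E(2r)\lesssim J_F(2r)\lesssim r^{1-m}\int_{\bC_{2r}(y)}F^{1/2}\vt^{1/2}d\mu$. H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{signed}]
We run a version of Gehring's argument \cite{Ge}. Let $\kappa_0=\lfloor2^{-n_0-2}k\rfloor$, and consider the $n_0$ blocks of integers $[2^a\kappa_0,2^{a+1}\kappa_0]$, $0\leq a<n_0$. Let $\Omega$ be the set of very good points with $r_{\kappa_0}(y)>0$.

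For $y\in\Omega$ and $\kappa<\kappa'$ we have $\Theta(r_\kappa)\lesssim\Theta(r_{\kappa'})$. This follows from Lemma \ref{bound} if $r_\kappa\geq e^{j_0}\Theta(r_{\kappa'})^{1/2}$, and from $\Theta(r_\kappa)=e^{-\kappa}r_\kappa^2$ otherwise. Thus $w_\kappa^2/\kappa\lesssim w_{\kappa'}^2/\kappa'$. There are at most $Q^2$ distances between points of $u(y)$, so the hypothesis of Lemma \ref{RH} holds throughout all but $C(\Lambda)$ of the blocks. Take $n_0\geq2C(\Lambda)$, and divide $\Omega$ into at most $2^{n_0}$ classes, according to the set of blocks on which it holds throughout.

Fix a class. Let $O_\kappa$ be the union of the open balls of radius $2r_\kappa(y)$ centered in it, and let $v(\kappa)=\cD(O_\kappa)$. This is nondecreasing in $\kappa$. Consider a block $[b,2b]$ on which Lemma \ref{RH} applies, and put $\theta=\Lambda/b$. In that lemma we may discard the set $\{\vt<c\theta e^{-\kappa}\}$, for a small constant $c$. Vitali's lemma then gives
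\[
\theta v(\kappa)\lesssim\int_{\pi^{-1}O_\kappa\cap\{\vt\geq c\theta e^{-\kappa}\}}\vt^\beta(\theta e^{-\kappa})^{1-\beta}d\mu.
\]
Summing the geometric series, we get
\[
\theta\sum_{b\leq\kappa\leq\kappa'}v(\kappa)\lesssim v(\kappa')\qquad\text{for }b\leq\kappa'\leq2b.
\]
So these partial sums grow by a factor $1+c'\theta$ at each step, and $v(2b)\geq e^{c''\Lambda}v(b)$ for large $\Lambda$. Fix $\Lambda$ with $e^{c''\Lambda}\geq2^{24}$. At least half of the blocks give this gain. Summing over the classes, the union $O$ of the sets $O_{\kappa_0}$ satisfies $\cD(O)\lesssim2^{-11n_0}\lambda$.

Now apply Lemma \ref{sum} to $\zeta$ with $j=\kappa_0-2m$. Cover $\{R>0\}$ by the fivefold enlargements of disjoint stopping balls $B_i$ of level $j$, for which $e^{-j}|B_i|\lesssim\cD(B_i)$. We sort them into three types.
\begin{itemize}
\item The balls whose centers have $\zeta<3\delta$ contribute $\lesssim j^{-10}\delta\lambda$.
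\item Among the others, those containing no very good point are controlled by \eqref{exc}.
\item If $B_i$ contains a very good point $y$, then $r_{\kappa_0}(y)$ is at least the diameter of $B_i$, so $B_i\subset O$.
\end{itemize}
Altogether,
\[
\sigma(\zeta)\lesssim2^{10n_0}k^{-10}\big(\delta+\eps^{-1}\delta^{-1}j_0^{-7}+2^{-11n_0}+o(1)\big)\lambda.
\]
Choosing $n_0$, $\delta$ and $j_0$ in turn, we obtain $(P_k)$ for all $k$ above some $k_1$ which does not depend on $\alpha$. Lemma \ref{base} provides $\alpha$ for the range $[k_0,k_1]$, and the theorem follows by induction.
\end{proof}

We will need a curved version. Let $N$ be a smooth small-slope graph with $|A|\leq1$ and mean curvature $H_N$. Now $\pi$ denotes the nearest point projection to $N$, $z=\bx-\pi(\bx)$, $\vt=\frac12|S-T_{\pi(\bx)}N|^2$, and balls are geodesic balls of $N$. Set
\[
\sigma_N=\pi_\#\big((2+2H_N\cdot z-\vt)\mu\big)-2Q\vol_N.
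\]

\begin{corollary}\label{curved}
Let $h$ be small and $r=h^{1/2}$. Let $\mu$ be an integral varifold over $B_{100r}(y)$, with $H\in L^2(\mu)$ and $|z|\leq h$ on its support. Suppose that $\mu(\pi^{-1}B)\leq(Q+\frac13)\vol B$ for all balls $B\subset B_{100r}(y)$ of radius at least $r$. If $0\leq\zeta\leq1$ is supported in $B_r(y)$ and $|\nabla\zeta|\leq1/r$, then
\[
\sigma_N(\zeta)\lesssim\int_{\pi^{-1}B_{50r}(y)}\Big(|\log h|^{-10}\vt+h^{1/4}|H-H_N|^2+|z|^2\Big)d\mu.
\]
\end{corollary}

\begin{proof}
Put $e^{-j}=h^{1/100}$ and $\cD=\pi_\#((\vt+h^{1/2}|H-H_N|^2)\mu)$. Testing the first variation with $z$ times the square of a cutoff, and using \eqref{divz}, we get
\[
\int_{\pi^{-1}B_{20r}(y)}\vt\,d\mu\lesssim hr^m+h\int_{\pi^{-1}B_{50r}(y)}|H-H_N|^2d\mu.
\]
If $\cD(B_{20r}(y))\geq e^{-2j}r^m$, it follows that $r^m\lesssim h^{1/4}\int|H-H_N|^2d\mu$. The claim then holds because $\sigma_N(\zeta)\lesssim r^m$.

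Otherwise define $r_j$ and $R$ as before, using radii at most $10r$ and centers in $B_{3r}(y)$. Fix such a center $x$ and use coordinates in which $T_xN$ is horizontal. For $t\leq10r$, the flat and normal cylinders of radius $t$ agree up to a factor $1+O(r)$ in the radius. On them $|\vt_{\rm flat}-\vt|\lesssim t$ and $\vt_{\rm flat}\leq2\vt+Ct^2$. By downward induction on dyadic radii, (A) applies at all radii $t\geq r_j(x)$, with an integer $q\leq Q$.

At such a scale the normalized integrals of $\vt_{\rm flat}$ and $|H|^2$ are $O(e^{-j})$ and $O(h^{1/2})$, so Theorem \ref{signed} applies. Passing from flat to normal coordinates changes the signed excess of a normalized test function by $O(rt^m)$. Hence \eqref{induct} holds for $\sigma_N$.

Over almost every point of $\{R=0\}$, the mass bound in (A) shows that the fiber has total multiplicity at most $Q$. The Jacobian of $\pi$ on $S$ is $1+H_N\cdot z-\vt/2+O(\vt^2+|z|^2)$. So there $\sigma_N\lesssim\pi_\#((e^{-j}\vt+|z|^2)\mu)$. Now sum as in Lemma \ref{sum}.
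\end{proof}

\section{Brakke flows over a mean curvature flow with errors}\label{sec_freq}

From now on $\bx=(x,y)\in\R^m\times\R^n$. For $X=(x,t)$, let $P_r(X)=B_r(x)\times(t-r^2,t+r^2)$, $d(X,X')=|x-x'|+|t-t'|^{1/2}$ and $|X|=d(X,0)$. We write $d\mu=d\mu_t\,dt$, and \emph{support} means the support of $\mu$. It contains the supports of all the $\mu_t$.

We use the standard theory of integral Brakke flows \cite{Bra,Il,Ec}. Put $\Box=\partial_t-\tr_S\nabla^2$. By Brakke's inequality,
\[
\nu(\Psi):=\int(\partial_t\Psi+\nabla\Psi\cdot H)\,d\mu=\int\Box\Psi\,d\mu
\]
defines a Radon measure with $\nu\geq|H|^2\mu$. The Gaussian density $\Theta$ is bounded below on the support. If $G$ is the backward heat kernel centered at $(\bx_1,t_1)$ and $\Psi\geq0$ has compact support, Huisken's monotonicity formula gives
\begin{equation}\label{mono}
\Theta(\bx_1,t_1)\Psi(\bx_1,t_1)\leq\int\Psi G\,d\mu_t+\int_t^{t_1}\!\!\int G\,\Box\Psi\,d\mu.
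\end{equation}

We consider flows in $\{|y|<1\}$ whose support stays away from $\{|y|=1\}$. The flow is \emph{full} on $P_r(X)$ if, at every time in this cylinder, its mass ratio over every ball of radius $r/100$ in $B_r(x)$ is within $\frac14$ of $Q$. A \emph{fit of height $h$} on $P_r(X)$ is a smooth solution $g$ of graphical MCF there, with $|Dg|\leq\eps_*$, such that $|y-g|\leq h$ on the support over $P_r(X)$. Here $\eps_*$ is a small constant. Such solutions satisfy interior estimates of all orders. So do their differences, which solve linear parabolic systems.

The main result of this section is:

\begin{theorem}\label{freq}
There are $N_0$ and $\eps_1>0$ with the following property. Suppose the flow is full on $P_{100}$ and $|y|\leq\eps_1$ on its support. Suppose that for each $r\leq100$ it has a fit of height $h(r)\leq\eps_1r^{100N_0}$ on $P_r(0)$, where $h(r)=O(r^N)$ as $r\to0$ for every $N$. Then over $B_{1/2}$, the measure $\mu_0$ is $Q$ times the volume measure of a smooth graph.
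\end{theorem}

We first need two lemmas about fits, and then the reference flow.

\begin{lemma}\label{full}
If the flow is full on $P_r(X)$ and has a fit of height $h\leq\eps_*r$ there, then it is full on every $P_s(X')\subset P_{0.9r}(X)$ with $s\geq h/\eps_*$. In particular, any two fits of height $h$ differ by $O(h)$ on $P_{0.8r}(X)$.
\end{lemma}

\begin{proof}
By iteration and scaling, it suffices to show that fullness passes from $P_1$ to cylinders in $P_{0.99}$ of radius at least $\frac1{100}$, when the support is close to a horizontal plane. A sequence of counterexamples would converge to an integral Brakke flow supported in a plane. As $H$ is normal, almost every slice of the limit is a constant integer multiple of the plane, and fullness identifies the integer as $Q$. For fixed $\phi\geq0$, the functions $\mu_t(\phi)-C_\phi t$ are nonincreasing. So the convergence is locally uniform in $t$, which is a contradiction.

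The last claim holds because fullness makes the projection of the support $O(h)$-dense at each time.
\end{proof}

\begin{lemma}\label{fit}
Suppose the flow is full on $P_1$ and has a fit $g$ of small height $h$ there. Let $N_t$ be the graph of $g(\cdot,t)$.
\begin{enumerate}
\item[(a)] Over $P_{1/2}$ we have $\sup|y-g|^2\lesssim\int_{P_1}|y-g|^2d\mu$ on the support.
\item[(b)] For Lipschitz functions $\Xi(\bx,S,t)$ supported over $P_{0.8}$,
\[
\int\Big|\int\Xi\,d\mu_t-Q\int_{N_t}\Xi\Big|\,dt\lesssim h^{1/2}\|\Xi\|_{\rm Lip}.
\]
\item[(c)] There is a solution $\hat g$ on $P_{1/2}$ with $|D^j(\hat g-g)|\leq C_jh$ for all $j$, such that for a fixed integer $l$,
\[
\Big|\int\zeta\,(y-\hat g)\,d\mu\Big|\lesssim h^{5/4}\|\zeta\|_{C^l}\qquad\text{for }\zeta\in C_c^\infty(P_{1/2}).
\]
\item[(d)] Given $\delta>0$, if $h$ and the $\mu$-measure of $\{\Theta<Q\}$ over $P_1$ are small enough, then $|y-\hat g|\leq\delta h$ on the support over $P_{1/4}$.
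\end{enumerate}
\end{lemma}

\begin{proof}
We shrink cylinders slightly without comment.

(a) By \eqref{divz}, $\Box|z|^2\leq-\vt+C|z|^2$. Apply \eqref{mono} to $e^{-Ct}|z|^2$ times the square of a cutoff. This gives (a), and also $\int\vt\,d\mu+\int\vt G\,d\mu\lesssim h^2$ on interior cylinders. Brakke's inequality gives $\int|H|^2d\mu\lesssim1$.

(b) Partition $N_t$ at scale $\rho=h^{1/2}$, where the flow is full by Lemma \ref{full}. On each piece use (A) relative to a tangent plane of $N_t$. If the smallness hypothesis of (A) fails, use the mass bound instead. In both cases the error in mass is $\lesssim\rho^{m+1}+\int(\vt+\rho^2|H|^2)\,d\mu_t$. Replacing $S$ by the tangent plane of $N_t$ costs $\int\vt^{1/2}d\mu_t$. Sum over the pieces and integrate in time.

(c) For a cutoff $\phi\geq0$, apply (b) to $\nu(\phi)=\int\Box\phi\,d\mu$ and to $\int\phi H\cdot H_N\,d\mu=-\int\dv_S(\phi H_N)\,d\mu$. Both equal $\int\phi|H_N|^2d\mu+O(h^{1/2})$. Therefore
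\[
(\nu-|H|^2\mu)(\phi)+\int\phi|H-H_N|^2d\mu\lesssim h^{1/2}.
\]
So if $|\Psi|\lesssim h$ on the support, then $\nu(\Psi)=\int\Psi|H_N|^2d\mu+O(h^{5/4})$. Take $\Psi=\zeta\cdot z$, with $\zeta$ a normal field on $N_t$. By Lemma \ref{linearized}, the normal-valued measure $v=Q^{-1}\pi_\#(z\mu)$ solves the linearization of MCF at $N_t$, up to a distribution of size $O(h^{5/4})$ in the dual of some $C^l$.

Cut off this error, and solve the linear equation with it as right hand side and zero initial data. By duality and Schauder estimates, the solution has the same size, after increasing $l$. Subtracting it from $v$ leaves an exact solution $w$ of the linearized equation. By interior regularity $w$ is smooth, with all derivatives $O(h)$.

The implicit function theorem gives a MCF which is the normal graph of $w+O(h^2)$, with the same bounds on derivatives. Let $\hat g$ be its graph function. On the support, $y-\hat g$ is a smooth linear image of $z-w$, up to $O(h^2)$. By (b), integrals of $w$ against $\mu$ and against $Q\vol_{N_t}dt$ differ by $O(h^{3/2})$. This proves (c).

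(d) Let $w$ be a component of $y-\hat g$. Then $|\Box w|+|\nabla^Sw|\lesssim\vt^{1/2}+h$. Take a point over $P_{3/8}$ with $\Theta\geq Q$. Apply \eqref{mono} to the nonnegative functions $Ch\pm w$ times a cutoff, and average smoothly over $t_1-t\in(\rho^2,2\rho^2)$.

The terms with $\Box$ are $O(\rho h)$. By (b), the average of $\int G\,d\mu_t$ is at most $Q+C\rho+C_\rho h^{1/2}$. By (c), the average of $\int wG\,d\mu_t$ is at most $C_\rho h^{5/4}$ in absolute value. Hence $|w|\leq C\rho h+C_\rho h^{5/4}$ at this point. Choose $\rho$ small, and then $h$. As the remaining points have small measure, the $L^2$ norm of $y-\hat g$ is an arbitrarily small multiple of $h$. Now use (a) for $\hat g$.
\end{proof}

Assume the hypotheses of Theorem \ref{freq}. Fix a small $\eps$, with $\eps_1\ll\eps\ll\eps_*$. For $Y\in P_{20}$, let $r_Y$ be the supremum of the radii $s\leq1$ such that $P_s(Y)$ has no fit of height $\eps s^{100}$. Define the $\frac1{100}$-Lipschitz function
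\[
\ell(X)=\sup_Y\big(r_Y-\tfrac1{100}d(X,Y)\big)_+.
\]
The function $g=0$ is a fit, and so are the fits at the origin, restricted to $P_s(Y)\subset P_{|Y|+s}(0)$. Hence $\sup\ell\to0$ as $\eps_1\to0$, and
\begin{equation}\label{ellorigin}
\ell(X)\leq(\eps|X|)^{N_0},\qquad\ell(X)=O(|X|^N)\text{ for every }N.
\end{equation}
By Lemma \ref{full} and induction on scales, the flow is full on $P_s(X)$ for $\ell(X)<s\leq1$.

\begin{lemma}\label{center}
There is a function $g$ on $P_{10}$ with $\|g\|_{C^{10}}\lesssim\eps$, whose graphs $N_t$ move with normal velocity $H_N+\cR$, such that
\[
|z|\lesssim\ell^{100}\text{ on the support},\qquad|\cR|+|\nabla\cR|+|\nabla^2\cR|\lesssim\ell^{120}.
\]
Moreover, if $X\in P_9$ and $\ell(X)>0$, there is $Y$ with $r_Y-\frac1{100}d(X,Y)\geq0.9\,\ell(X)$, such that $\ell$ is comparable to $r_Y$ on $P_{2r_Y}(Y)$ and
\begin{equation}\label{lower}
\int_{P_{2r_Y}(Y)}|z|^2d\mu\gtrsim\eps^2r_Y^{m+202}.
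\end{equation}
\end{lemma}

\begin{proof}
For $s>\ell(X)$, let $\hat g_{X,s}$ be obtained from a fit of height $\eps s^{100}$ on $P_s(X)$ by Lemma \ref{fit}(c). Two overlapping fits of comparable size differ by $O(\eps s^{100-j})$ in derivatives of parabolic order $j$. Summing over dyadic scales, starting from $g=0$, we see that all the $\hat g_{X,s}$ have $C^{11}$ norm $\lesssim\eps$ on interior cylinders.

The refined fits agree much better. At unit scale, with $h=\eps s^{99}$, Lemma \ref{fit}(b) and (c) show that the difference of two of them is $O(h^{5/4})$ as a distribution. Since it solves a linear parabolic system, it is $O(h^{5/4})$ in every interior $C^j$ norm. In the original scale, its derivatives of parabolic order $j$ are $O(\eps s^{124-j})$.

For $a>0$ let $\ell_a=\max(\ell,a)$. Take a partition of unity $\theta_i$ subordinate to cylinders $P_{\ell_a(X_i)}(X_i)$ of bounded overlap, with the scale invariant derivative bounds. Put $g_a=\sum\theta_i\,\hat g_{X_i,100\ell_a(X_i)}$. Locally $g_a$ is an exact solution plus a term whose derivatives of order $j$ are $O(\eps\ell_a^{124-j})$. This gives the stated bounds with $\ell_a$ in place of $\ell$. Let $a\to0$ along a subsequence.

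For the last claim, choose $Y$ which nearly attains the supremum defining $\ell(X)$. Then $r_Y\leq\ell(Y)\leq1.2\,r_Y$, so $\ell$ is comparable to $r_Y$ on $P_{2r_Y}(Y)$. There, $g$ is within $O(\eps r_Y^{124})$ of the solution $\hat g=\hat g_{Y,100r_Y}$. For some $s\in(r_Y/2,r_Y]$, this solution is not a fit of height $\eps s^{100}$ on $P_s(Y)$. Lemma \ref{fit}(a), applied to $\hat g$ on $P_{2s}(Y)$, gives \eqref{lower}.
\end{proof}

Let $o_t\in N_t$ be the normal trajectory through the point of $N_0$ above $x=0$, and let $\rho(x,t)$ be the geodesic distance in $N_t$ from $o_t$. For $R\in[1,2]$, consider the property
\begin{equation}\tag*{$(L,R)$}
\ell\leq e^{-L}\quad\text{on}\quad\{\rho(x,0)\leq R,\ |t|\leq L^{-6}\}.
\end{equation}

\begin{lemma}\label{step}
If $L$ is large and $(L,R)$ holds, then so does $(2L,R-7/L)$. Moreover, the flow has a fit of height $e^{-cL^4}$ over the latter region.
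\end{lemma}

\begin{proof}
Put $\delta=1/L$. In this proof $o(1)$ refers to $L\to\infty$, with $\eps$ fixed.

First we check that $\ell$ is determined locally. Suppose $\rho(x,0)\leq R-\delta/4$ and $|t|\leq0.9L^{-6}$, and let $r_Y>\frac1{100}d(X,Y)$. Move from $X$ towards $Y$ by the fraction $L^{-7}$ of the segment. We remain in the region of $(L,R)$, and the distance to $Y$ drops by at least $\frac12L^{-7}d(X,Y)$. Hence
\begin{equation}\label{local}
d(X,Y)\leq200L^7e^{-L},\qquad\text{and so}\quad r_Y\leq e^{-L}.
\end{equation}

\emph{Step 1: the weight.} Let $T=-t$, $T_0=\frac12L^{-6}$, $s=\log(T_0/T)\geq0$, and $\psi(s)=2s-\log(1+s)$. Let $s_*\in(1,2)$ be the maximum point of $e^{-s}\psi(s)$. Define $\tau$ by $4T_0\tau e^{-s_*}\psi(s_*)=(R-\delta)^2$, so that $\tau$ is comparable to $L^6$. Set
\[
f=\tau\psi(s)-\frac{\rho^2}{4T},\qquad\lambda=\tau\psi'(s)+1-\frac m2,\qquad\kappa=\frac\lambda{2T},
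\]
and extend $f$ off $N_t$ by
\[
\Phi=f\circ\pi+H_N\cdot z-\frac\kappa2|z|^2.
\]
The term $-\frac\kappa2|z|^2$ compares the frequency $U$ with the increasing barrier $\lambda/2$.

All coefficients below are bounded by $(\tau/T)^{C_0}$ for a constant $C_0$. Let $\chi$ be a smooth function of $f+C_0s$ which vanishes where this is at most $1$, and equals $1$ where it is at least $2$. We extend $\chi$ by $\pi$. It vanishes near $s=0$. On its support $\rho\leq R-\delta/2$ and $\rho^2\lesssim e^{-s/2}$.

Where $f+C_0s\leq3$ we have $e^f\lesssim(T/T_0)^{C_0}$. So the terms supported in this region, in particular all terms involving a derivative of $\chi$, have total space-time integral at most $\tau^C$. Here we use $\int(1+|H|^2)\,d\mu\lesssim1$. We call these \emph{edge terms}.

By $(L,R)$ and \eqref{ellorigin}, on and near the support of $\chi$ we have $\ell\leq\bar\ell:=e^{-L/2-N_0s/8}$. We fix $N_0=16(C_0+1)$, so that
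\begin{equation}\label{tiny}
\bar\ell^{\,1/2}(\tau/T)^{C_0}=o(1)e^{-s}.
\end{equation}
In particular, $e^\Phi$ and $e^f$ are comparable on the support of the flow.

\emph{Step 2: Brakke's inequality.} Let $H_\Phi=H-S^\perp\nabla\Phi$. For every compactly supported vector field $\xi$, the first variation formula reads
\begin{equation}\label{firstvar}
\int e^\Phi\big(\dv_S\xi+\nabla\Phi\cdot\xi+H_\Phi\cdot\xi\big)\,d\mu_t=0.
\end{equation}
Define
\begin{gather*}
\cE=\int\chi e^\Phi d\mu_t-Q\int_{N_t}\chi e^f,\qquad I=\int\chi e^f|z|^2d\mu_t,\qquad D=\int\chi e^f\vt\,d\mu_t,\\
W=\int\chi e^\Phi|H_\Phi|^2d\mu_t,\qquad\cP=W+\frac{\tau I}{4T^2(1+s)^2}.
\end{gather*}
Use Brakke's inequality for $\chi e^\Phi$, and add \eqref{firstvar} with $\xi=\chi\nabla\Phi$. In the integrated sense, and up to edge terms, we obtain
\begin{equation}\label{brakke}
\cE'\leq-W+\int\chi e^\Phi p\,d\mu_t-Q\int_{N_t}\chi e^fp_0,\qquad p=\partial_t\Phi+|\nabla\Phi|^2+\tr_S\nabla^2\Phi,
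\end{equation}
where $p_0$ is the value of $p$ on $N_t$ and its tangent planes (see Lemma \ref{expansion}).

Taking $\xi=\chi z$ in \eqref{firstvar} and using \eqref{divz}, we get $D\lesssim\kappa I+(IW)^{1/2}$. Therefore, up to edge terms,
\begin{equation}\label{Dbound}
(1+s)^{-2}D/T\lesssim\cP.
\end{equation}
Call an integrand \emph{small} if it is bounded by
\begin{equation}\label{small}
(C\eps+o(1))(1+s)^{-2}\Big(\frac\vt T+\frac{\tau|z|^2}{T^2}+|H_\Phi|^2\Big).
\end{equation}
By \eqref{Dbound}, its integral against $\chi e^f\mu_t$ is at most $(C\eps+o(1))\cP$, up to edge terms.

\emph{Step 3: the frequency inequality.} By Lemma \ref{expansion}, up to small terms and edge terms, we may replace $p$ in \eqref{brakke} by
\[
p_0-\frac{\lambda-1}{2T}\vt+\Big(\kappa^2-\frac{\kappa_t}2\Big)|z|^2+\mathbf c\cdot z,
\]
where $p_0=(\lambda-1+O(\eps e^{-s/2}))/T$ and $|\mathbf c|\lesssim(\tau/T)^{C_0}\ell^{120}$. Next we expand
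\[
e^{\Phi-f}=\Big(1+H_N\cdot z-\frac\vt2\Big)+\frac\vt2-\frac\kappa2|z|^2+O(|z|^2)
\]
in the term with $p_0$. The first bracket produces the signed excess, and the terms with $\vt$ cancel. Since $\kappa_t=\lambda_t/2T+\kappa/T$, the coefficient of $|z|^2$ becomes
\[
\kappa^2-\frac{\kappa_t}2-\frac{(\lambda-1)\kappa}{2T}=-\frac{\lambda_t}{4T}=-\frac{\tau}{4T^2(1+s)^2}.
\]
The remainders are small, as $\tau T\lesssim e^{-s}$. Thus, up to edge terms,
\begin{equation}\label{freqineq}
\cE'\leq-(1-C\eps-o(1))\cP+\tfrac12\sigma_{N_t}(\chi e^fp_0)+\int\chi e^\Phi\,\mathbf c\cdot z\,d\mu_t.
\end{equation}

The function $\chi e^fp_0$ is nonnegative, and $e^fp_0$ varies slowly at scale $\bar\ell$. Apply Corollary \ref{curved} with $h=\bar\ell^{\,2}$ and a partition of unity. Its mass hypothesis holds by fullness. Up to edge terms we get
\[
\sigma_{N_t}(\chi e^fp_0)\lesssim\frac\tau T\Big((L+s)^{-10}D+\bar\ell^{\,1/2}\int\chi e^f|H-H_N|^2d\mu_t+I\Big).
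\]
Each term is $o(1)\cP$. For the first, use \eqref{Dbound} and $\tau(L+s)^{-10}\lesssim L^{-2}(1+s)^{-2}$. For the second, use \eqref{tiny} and
\[
|H-H_N|^2\lesssim|H_\Phi|^2+(\tau/T)^2(\vt+|z|^2).
\]
For the third, use $T\leq T_0e^{-s}$.

By \eqref{tiny}, the last term in \eqref{freqineq} is at most $o(1)\int\chi e^{f-s}(|z|^2+\ell^{200})\,d\mu_t$. To control $\ell^{200}$ we use the cylinders of Lemma \ref{center}. By \eqref{local} and \eqref{ellorigin}, the weight $e^{f-s}$ varies by a bounded factor on their enlargements. Choose a maximal disjoint family for each dyadic size. As $\ell$ is comparable to $r_Y$ on $P_{2r_Y}(Y)$, the chosen cylinders have bounded overlap. So \eqref{lower} gives, up to edge terms,
\[
\int\chi e^{f-s}\ell^{200}d\mu\lesssim\eps^{-2}\int e^{-s}I\,dt.
\]

Finally, we check the endpoint. As $T\to0$, the weight grows like a power of $1/T$, while $z$ vanishes to infinite order. So all the integrals involving $I$ converge. Lemma \ref{fit}(b), applied to the fits at the origin, gives $\int_{-2T}^{-T}|\cE|\,dt=O(T^N)$ for every $N$. Hence $\cE\to0$ along some sequence $t\to0$. Integrating \eqref{freqineq}, for $\eps$ small and $L$ large we conclude that
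\begin{equation}\label{carleman}
\int_{-T_0}^0\frac{\tau I}{T^2(1+s)^2}\,dt\leq\tau^C.
\end{equation}

\emph{Step 4: propagation.} On $\{\rho\leq R-2\delta,\ |s-s_*|\leq\delta\}$ we have $f\geq c\tau\delta$. So by \eqref{carleman}, \eqref{lower} and \eqref{local}, we have $\ell\leq e^{-cL^5}$ on $\{\rho\leq R-3\delta\}$ at the time $t_*=-T_0e^{-s_*}$. The same bound then holds for $|z|$.

Let $N'_t$ be the smooth graphical MCF starting at time $t_*$ from $N_{t_*}$, cut off outside $B_5$. It exists beyond time $T_0$, with $C^4$ norm $\lesssim\eps$. The distance $d'$ from $N'_t$ satisfies $\Box d'^2\leq Cd'^2-|\nabla^Sd'|^2$. Apply \eqref{mono} to $e^{-Ct}d'^2$ times the square of a cutoff at scale $\delta$. For $\rho\leq R-4\delta$ and $t_*<t<T_0$, it gives
\[
d'^2\lesssim e^{-cL^5}+\tau^Ce^{-c\delta^2/T_0}\leq e^{-c'L^4}\qquad\text{on the support}.
\]
This is the asserted fit. It shows that $r_Y\leq e^{-2L}$ when $\rho\leq R-5\delta$ and $|t|\leq2(2L)^{-6}<|t_*|$, since the radii above $e^{-L}$ are already covered by $(L,R)$. By \eqref{local}, $(2L,R-7\delta)$ follows.
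\end{proof}

\begin{proof}[Proof of Theorem \ref{freq}]
Fix $\eps$ and a large $L_0$ for which Lemma \ref{step} holds. If $\eps_1$ is small, then $(L_0,2)$ holds. Iterate the lemma with $L_i=2^iL_0$. The total loss of radius is $14/L_0$, so $\ell(\cdot,0)=0$ on a neighborhood of $B_{1/2}$. Hence the support of $\mu_0$ over this neighborhood lies in $N_0$.

By Lemma \ref{full} and interior estimates, consecutive fits given by Lemma \ref{step} differ at time $0$ by at most $L_i^{C_j}e^{-cL_i^4}$ in $C^j$. They converge to $g(\cdot,0)$, which is therefore $C^\infty$ there.

At each point of this graph the flow is full at all small scales, and the supports of its blow-ups converge to a plane. The compactness argument of Lemma \ref{full} shows that $\mu_0$ has density exactly $Q$ at the point. This proves the theorem.
\end{proof}

\section{Proof of the main theorem}\label{sec_proof}

It remains to reduce the two theorems of the introduction to Theorem \ref{freq}.

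\begin{proof}[Proof of Theorem \ref{ucp}]
Translate $(\bx_0,t_0)$ to the origin, make $\Pi$ horizontal, and rescale parabolically from a small scale $r_0$. By \eqref{mono}, the supports of the blow-ups converge to $\Pi\times\R$. So, after restricting to $\{|y|<1\}$, the flow is full on $P_{100}$ and satisfies $|y|\leq\eps_1$. The rescaled fits have heights at most $C_Nr_0^{N-1}r^N$ for every $N$. For small $r_0$, Theorem \ref{freq} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the monotonicity formula, the $\mu$-measure of a small parabolic ball of radius $r$ centered on the support is locally comparable to $r^{m+2}$. So the Lebesgue differentiation theorem holds for $\mu$ on such balls. For $\mu$-almost every $(\bx_0,t_0)$:
\begin{enumerate}
\item[(i)] $\mu_{t_0}$ has an approximate tangent plane $\Pi$ at $\bx_0$, with an integer multiplicity $Q\geq1$;
\item[(ii)] the parabolic ball of radius $r$ about $(\bx_0,t_0)$ has $\nu$-measure $O(r^{m+2})$.
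\end{enumerate}
Under parabolic rescaling, $\nu$ is multiplied by $r^{-m}$. So by (ii), both $\nu$ and $\int|H|^2d\mu$ tend to zero locally along the blow-ups. For $\phi\geq0$ independent of time,
\[
|\mu_{t_2}(\phi)-\mu_{t_1}(\phi)|\leq\int_{t_1}^{t_2}\!\!\int|\nabla\phi||H|\,d\mu+\int_{\{t_1\leq t\leq t_2\}}\phi\,d\nu.
\]
With (i), this shows that the blow-ups converge to the static plane $\Pi$ with multiplicity $Q$, locally uniformly in $t\in\R$. In particular, $\Theta=Q$ at this point, and $\Theta$ is an integer $\mu$-almost everywhere. Discarding another null set, we may assume:
\begin{enumerate}
\item[(iii)] $(\bx_0,t_0)$ is a point of $\mu$-density one of $\{\Theta=Q\}$.
\end{enumerate}

Fix such a point. At a small scale the flow is full, and $g=0$ is a fit of small height. By (iii) and Lemma \ref{full}, we can iterate Lemma \ref{fit}(d) on the cylinders of radii $4^{-i}$. The slopes of the fits remain small, since their increments are summable. As $i\to\infty$, the factor $\delta$ can be taken to tend to zero. So the heights of the fits are $O(r^N)$ for every $N$. Their slopes tend to zero on interior cylinders, because the supports converge to $\Pi$. By Theorem \ref{ucp}, near $\bx_0$ the measure $\mu_{t_0}$ is $Q$ times the volume measure of a smooth submanifold.

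Let $\Sigma_t$ be the relatively closed set of points in the support of $\mu_t$ which have no such neighborhood. We have shown that $\bigcup_t\Sigma_t\times\{t\}$ is a $\mu$-null subset of the support. By the lower density bound and Vitali's lemma, it can locally be covered by parabolic balls with $\sum r_i^{m+2}$ arbitrarily small. The integral in $t$ of the Hausdorff content $\cH^m_\infty(\Sigma_t)$ is locally bounded by a multiple of this sum. Hence $\cH^m(\Sigma_t)=0$ for almost every $t$.
\end{proof}

\appendix

\section{The normal gauge over a mean curvature flow with errors}

Let $N_t$ move with normal velocity $V=H_N+\cR$. Suppose that $A$, $V$ and their derivatives up to order three are $O(\eps)$; in Lemma \ref{linearized} it is enough that they are bounded. Let $\Pi$ be the tangent plane at $\pi(\bx)$, and put $A^z=A\cdot z$. Differentiating the relation $z\perp\Pi$ gives
\begin{equation}\label{dpi}
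D\pi=(1-A^z)^{-1}\Pi,\qquad\partial_t\pi=V+(1-A^z)^{-1}(\nabla^\perp V\cdot z).
\end{equation}
The tangential block of $S-\Pi$ is $-B$, where $B\geq0$ and $\tr B=\vt$. The normal block has trace $\vt$, and the mixed block $S'=\Pi^\perp S\Pi$ satisfies $|S'|^2\leq\vt$. Hence
\begin{equation}\label{divz}
\dv_Sz=\vt-H_N\cdot z+O(\eps|z|^2+|z|\vt).
\end{equation}
If $\mathbf b$ is a normal-valued one-form on $N_t$, we regard $\mathbf b\cdot z$ as a tangent field. Then
\begin{equation}\label{divb}
\dv_S(\mathbf b\cdot z)=\langle\mathbf b,S'\rangle+(\dv\mathbf b)\cdot z+O\big(|\nabla\mathbf b||z|(|z|+\vt)+\eps|\mathbf b||z|\vt^{1/2}\big).
\end{equation}

When $\cR=0$, the linearization of MCF at $N_t$ is $\nabla_t^\perp v=\mathcal Jv$, where $\mathcal Jv=\Delta^\perp v+\langle A^v,A\rangle$. Its adjoint with respect to $\vol_{N_t}dt$ appears in the next lemma.

\begin{lemma}\label{linearized}
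In the setting of Lemma \ref{fit}, for every normal field $\zeta$ supported over $P_{0.8}$,
\[
\nu(\zeta\cdot z)=\int(\nabla_t^\perp\zeta+\mathcal J\zeta)\cdot z\,d\mu+O(h^2\|\zeta\|_{C^3}).
\]
Consequently $\int(\nabla_t^\perp\zeta+\mathcal J\zeta-|H_N|^2\zeta)\cdot z\,d\mu=O(h^{5/4}\|\zeta\|_{C^3})$.
\end{lemma}

\begin{proof}
Let $\Psi=\zeta\cdot z$. By \eqref{dpi}, $\partial_t\Psi=-\zeta\cdot H_N+\nabla_t^\perp\zeta\cdot z+O(h^2)$. Also $\nabla\Psi$ is $\zeta$ plus a tangent field of size $O(h)$, whose product with $H$ is $O(h\vt^{1/2}|H|)$. Next,
\[
-\dv_S(\zeta\circ\pi)=\zeta\cdot H_N+\langle A^\zeta,A^z\rangle-\langle\nabla^\perp\zeta,S'\rangle+O(\vt+h^2).
\]
By \eqref{divb} with $\mathbf b=\nabla^\perp\zeta$, the integral of $-\langle\nabla^\perp\zeta,S'\rangle$ equals that of $\Delta^\perp\zeta\cdot z$, up to errors of the same types. Add these identities, and use $\int\vt\,d\mu\lesssim h^2$ and $\int|H|^2d\mu\lesssim1$. The second claim follows from $\nu(\Psi)=\int\Psi|H_N|^2d\mu+O(h^{5/4})$.
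\end{proof}

\begin{lemma}\label{expansion}
In the setting of Lemma \ref{step}, $p_0=(\lambda-1+O(\eps e^{-s/2}))/T$ on the support of $\chi$. Up to edge terms, $\frac d{dt}\int_{N_t}\chi e^f=\int_{N_t}\chi e^fp_0$. Up to edge terms and integrals of small terms,
\[
\int\chi e^\Phi p\,d\mu_t=\int\chi e^\Phi\Big(p_0-\frac{\lambda-1}{2T}\vt+\Big(\kappa^2-\frac{\kappa_t}2\Big)|z|^2+\mathbf c\cdot z\Big)d\mu_t,
\]
where $|\mathbf c|\lesssim(\tau/T)^{C_0}(|\cR|+|\nabla\cR|+|\nabla^2\cR|)$.
\end{lemma}

\begin{proof}
Let $f_t$ be the time derivative along normal trajectories, and put $\Phi_1=f\circ\pi+H_N\cdot z$. By \eqref{dpi},
\begin{align*}
\nabla\Phi&=(1-A^z)^{-1}(\nabla f+\nabla^\perp H_N\cdot z)+H_N-\kappa z,\\
\partial_t\Phi&=f_t+(\nabla f+\nabla^\perp H_N\cdot z)\cdot(1-A^z)^{-1}(\nabla^\perp V\cdot z)\\
&\qquad+\nabla_t^\perp H_N\cdot z-(H_N-\kappa z)\cdot V-\tfrac12\kappa_t|z|^2.
\end{align*}
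At $z=0$, the Hessian of $\Phi_1$ has tangential block $\nabla^2f-A^{H_N}$, normal block zero, and mixed block $\mathbf b=A(\nabla f,\cdot)+\nabla^\perp H_N$. Therefore
\[
p_0=f_t+|\nabla f|^2+\Delta f-H_N\cdot V.
\]
This gives the formula for the derivative of $\int_{N_t}\chi e^f$. The estimate for $p_0$ follows from $\nabla^2(\rho^2/2)=1+O(\eps\rho^2)$ and $\partial_t\rho^2=O(\eps\rho^2)$.

For $z\neq0$, the Hessian of $\Phi_1$ is affine in $(\nabla f,\nabla^2f)$, with coefficients which are smooth in $z$ and whose $z$-derivatives are $O(\eps)$. The Hessian of $\frac12|z|^2$ contributes \eqref{divz}. Taylor expansion now gives a normal field $\mathbf a$ such that
\[
p=p_0+\mathbf a\cdot z+2\langle\mathbf b,S'\rangle+\Big(\frac1{2T}-\kappa\Big)\vt+\Big(\kappa^2-\frac{\kappa_t}2\Big)|z|^2+\mathrm{Err},
\]
where
\[
|\mathrm{Err}|\lesssim\eps\Big(\frac{\rho^2}{T^2}+\frac\tau T\Big)|z|^2+\frac\eps T|z|\vt^{1/2}+\eps\Big(1+\frac{\rho^2}T\Big)\vt+\kappa|z|\vt.
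\]
We have $\rho^2+\tau T+T^{1/2}\lesssim e^{-s/2}$ and $|z|\vt^{1/2}/T\leq T^{-1/2}\vt+T^{-3/2}|z|^2$. With \eqref{tiny}, this shows that $\mathrm{Err}$ is small in the sense of \eqref{small}.

Next take $\xi=\chi\,\mathbf b\cdot z$ in \eqref{firstvar}. We have $|\mathbf b|\lesssim\eps(1+\rho/T)$, $|\nabla\mathbf b|\lesssim\eps/T$ and $|H_\Phi\cdot\xi|\lesssim\vt^{1/2}|H_\Phi||\xi|$. So by \eqref{divb}, we may replace $\langle\mathbf b,S'\rangle$ by $-(\dv\mathbf b+\mathbf b(\nabla f))\cdot z$, up to small terms and edge terms. This proves the expansion, with
\[
\mathbf c=\mathbf a-2\dv\mathbf b-2\mathbf b(\nabla f).
\]

We identify $\mathbf c$ without computing $\mathbf a$. Let $v$ be a normal field with compact support in space-time, and let $N^\theta_t$ be the graph of $\theta v$, with normal velocity $V^\theta$. The computation leading to \eqref{brakke} is an identity for smooth families. It shows that
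\[
\iint_{N^\theta_t}e^\Phi\big(p-H_\Phi\cdot(V^\theta-S^\perp\nabla\Phi)\big)\,dt,
\]
taken over a fixed neighborhood of the support of $v$, does not depend on $\theta$. At $\theta=0$ we have $H_\Phi=0$ and $V^\theta-S^\perp\nabla\Phi=\cR$. Also $e^\Phi$ times the area element has zero derivative at $\theta=0$, because of the term $H_N\cdot z$ in $\Phi$. Differentiating, we obtain
\[
\iint_{N_t}e^f\,\mathbf c\cdot v\,dt=\iint_{N_t}e^f\,\cR\cdot\mathcal Lv\,dt,
\]
where $\mathcal L$ is the linearization of $H_\Phi$. This is a second order operator in the space variables. Its coefficients, their first two derivatives, and the derivatives of $f$ are bounded by powers of $\tau/T$. Thus $\mathbf c=\mathcal L^*\cR$, with the adjoint taken with respect to $e^f\vol_{N_t}$, and the bound follows.
\end{proof}

\end{document}
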